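# The roughening transition of the 3D Ising interface with isotropic Kac interactions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider an Ising ferromagnet in a box of $\mathbb Z^3$, with plus boundary conditions above the middle plane and minus boundary conditions below it. At low temperature the interface between the two phases is rigid. It has been predicted since the 1970s that the interface becomes rough strictly below the critical temperature.

We prove this for the Kac–Ising model with couplings $(1-R^2\Delta)^{-1}$, which decay exponentially and have all the symmetries of the lattice. For every large fixed $R$, the Dobrushin state equals $\frac12(\mu^++\mu^-)$ on an explicit interval of subcritical temperatures. The same proof yields a rough phase for the isotropic nearest-neighbor $\varphi^4$ model at weak coupling. Our argument extracts an integer-valued height function from a noisy observation of the interface, and then removes the integer constraint one scale at a time.

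## 1. Introduction, main results, and key ideas

The behavior of a phase boundary near a wall is governed by how it fluctuates in the bulk. In two dimensions, the Ising interface wanders at every subcritical temperature. When a weak field presses it against a wall, these fluctuations produce the cube-root scaling of critical pre-wetting, analyzed by Ganguly and Gheissari [GG] and by Ioffe, Ott, Shlosman and Velenik [IOSV].

In three dimensions, the lattice can suppress the fluctuations. Dobrushin [Do] proved that the horizontal interface is rigid at low temperature, and van Beijeren [vB] extended this up to the planar critical temperature. Since the work of Weeks, Gilmer and Leamy [WGL], one expects a *roughening transition*: on an interval of temperatures below the critical one, the phases coexist but the interface is delocalized (see also [BFL]). Only in that regime should a wetting layer grow continuously, as it does in the plane.

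For the solid-on-solid and discrete Gaussian approximations of the interface, a rough phase was established by Fröhlich and Spencer [FS]; see [La, LO, AHPS, DEG] for other proofs and extensions. For the Ising model itself, Laslier and Lubetzky [LL] recently proved Gaussian free field fluctuations for *tilted* interfaces at low temperature, and Jiang and Lang [JL] proved that there is no roughening in dimensions $d\ge4$. To our knowledge, the roughening transition had not been established for any Ising ferromagnet with the symmetries of $\mathbb Z^3$. Three obstacles separate it from the height-function results.

1. The interface can only be rough near criticality, where it is thick and has no microscopic height.
2. It is coupled to an infinite bulk, so shifting a column of spins has unbounded cost.
3. The pinning by the lattice is weak but does not vanish, so no Mermin–Wagner argument applies directly.

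We now define the model. Let $\Delta$ be the graph Laplacian on $\mathbb Z^3$ and let
$$J=(1-R^2\Delta)^{-1}.$$
This kernel is positive, has total mass one, and decays exponentially on the scale $R$. Let $\Lambda_N=[-N,N]^2\times[-N,N-1]$. Define
$$\mu^{\pm}_{\beta,N}(\sigma)\propto\exp\Big(\beta\sum_{\{u,v\}\cap\Lambda_N\ne\emptyset}J(u,v)\sigma_u\sigma_v\Big),$$
where, outside $\Lambda_N$, $\sigma_v=+1$ if $v_3\ge0$ and $\sigma_v=-1$ otherwise. Let $\mu_\beta^+,\mu_\beta^-$ be the pure phases and $\beta_c$ the critical point.

### 1.1. Statements of main results

**Theorem 1.1.** *There is $C$ such that for all large $R$ we have $\beta_c\le1+CR^{-2}$, and the following hold.*

*(a) If $R^{-2}(\log R)^C\le\beta-1\le R^{-2/3}(\log R)^{-C}$, then $\mu^\pm_{\beta,N}\to\frac12(\mu_\beta^++\mu_\beta^-)$ as $N\to\infty$.*

*(b) If $\beta\ge CR^2$, then no limit point of $\mu^\pm_{\beta,N}$ is translation invariant.*

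The new statement is (a); the rest follows from classical inequalities. Heuristically, roughening occurs when the surface tension, of order $R(\beta-1)^{3/2}$, is of order one. The exponent $2/3$ should therefore be sharp, but we do not prove this. The nearest-neighbor Ising model remains open.

**Nearest-neighbor interactions.** Consider real fields with Hamiltonian
$$\tfrac12\sum_{u\sim v}(\psi_u-\psi_v)^2+\sum_vV(\psi_v).\tag{1.1}$$
Place the model on $(\mathbb Z/2N\mathbb Z)^2\times[-H,H]$, with zero boundary values and an external field equal to $h$ on $\{v_3\ge0\}$ and $-h$ elsewhere. An *interface state* is any limit point as $N,H\to\infty$ and $h\downarrow0$, in any order.

**Theorem 1.2.** *Let $V(a)=\lambda(a^2-M^2)^2$. There is $C$ such that if $\lambda$ is small and $|\log\lambda|^C\le M\le\lambda^{-1/6}|\log\lambda|^{-C}$, then the model has long-range order and every interface state is translation invariant.*

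**The general result.** Call an even $C^2$ function $V$ an *$(M,\xi)$-double well* if $V(M)=V'(M)=0$ and $T=1+\xi^2V''$ has the following properties:

- $T(a)$ is nondecreasing and $T(a)/a^2$ is nonincreasing on $(0,\infty)$;
- $|T(a)-3a^2/M^2|\le1/100$ on $[0,10M]$.

A Gibbs state $\mu$ is *tempered* if $\sup_v\mu(\psi_v^2)<\infty$.

**Theorem 1.3.** *There are $C_0,\xi_0$ such that the following holds. Let $V$ be an $(M,\xi)$-double well with $\xi\ge\xi_0$ and*
$$(\log\xi)^{C_0}\le M\le\xi^{1/2}(\log\xi)^{-C_0}.$$
*Let $\mu$ be a tempered Gibbs state of (1.1) that is invariant under horizontal translations and reflection positive in all the planes $\{v_i=k\}$, $i\in\{1,2\}$, $k\in\mathbb Z$. Then $\mu$ is invariant under vertical translations.*

### 1.2. Main ideas in the proofs

**A height function from a noisy observation.** We cut space into vertical stacks of cubes, each cube slightly larger than the correlation length $\xi$. Each stack is lifted by an independent uniform integer $h_x$. We observe the field through a very noisy channel on the cubes near the interface, and we record the outcome relative to the stacks. Given this record, $(h_x)$ is a height function that locates the interface, and the bulk has been integrated out. As in stochastic localization [El], the observation makes the potential convex where it is applied.

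**Locality.** The observed cubes screen the two phases from each other. A monotone comparison then gives exponential decay of correlations, uniformly in the shape of the interface. This step plays the role of the enlargement couplings of [GG]. It shows that the Hamiltonian of $h$ is linear, up to local terms of size roughly $M^2/\xi$. Reflection positivity is used only to show that the places where the interface is steep or folded are sparse.

**Removing the integer constraint.** We turn $h$ into a real-valued gradient field that must be an integer only at a sparse set of *charges*. Integrating out one spin wave around a cluster of charges erases the cluster exactly, with high probability. Clusters that survive are retried at larger scales. The multi-scale treatment of charges goes back to [FS], and the freezing of rare regions to [ISV]. Once the charges are gone, a Mermin–Wagner argument applies.

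### 1.3. Organization of the article

Section 2 contains tail and Peierls estimates. Section 3 controls the geometry of the interface. Section 4 derives the law of the heights, and Section 5 proves that they delocalize. The main theorems are deduced in Section 6. The proof of the covariance estimates used in Section 4 is deferred to Section 7.

## 2. Double-well fields, Peierls estimates, and other preliminaries

### 2.1. Notational disclaimers

We work under the hypotheses of Theorem 1.3. Distances are in the sup norm, and $e=(0,0,1)$.

We first fix small constants $\delta_2\gg\delta_1=25\delta_0$. We then fix, in this order, large integers $P$, $L_0$, $m$, $W=m^2$ and $W'$. Finally we take $\xi$ large. Constants $c,C$ do not depend on $P,L_0,m,W'$, while $C'$ may. The symbol $\varepsilon$ denotes a quantity that tends to zero as $\xi\to\infty$. Set
$$\kappa=\xi^{-2},\qquad\theta=2/\xi,\qquad A=\lceil\log^2\xi\rceil,\qquad G=(-\Delta+\kappa)^{-1},$$
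so that $G(u,v)\le Ce^{-c|u-v|/\xi}/(1+|u-v|)$. We may assume $M\ge A^{10}$.

Let $\ell\in[A\xi,2A\xi]$ be a multiple of $W'$. A *cube* has side $\ell$. We regard it as closed when measuring distances, and as half-open when summing over its sites. For a function $b$ on a cube $Q$, let $\|b\|_*$ be the norm dual to $(\sum_{u\sim v\in Q}(f_u-f_v)^2+\kappa\sum_Qf_v^2)^{1/2}$. Note that $\|b\|_*\le\xi\|b\|_2$.

For $\rho,\eta\in(0,1]$, a double well satisfies
$$(|a|-M)^2\le C\xi^2V(a),\qquad V(M+\rho w)\le V(M+w)+C\kappa w^2,\tag{2.1}$$
$$V(a+x)\le(1+\eta)V(a)+C\eta^{-3}\kappa(1+x^4).\tag{2.2}$$
For (2.2), note that $V'^2\le2VV''$, $V''\le CV/a^2$ and $\xi^2V''\le4a^2/M^2$ when $a\ge2M$. Hence $(1+\xi^2V)^{1/4}$ is $C$-Lipschitz. Comparing $T$ with $\min(3a^2/M^2,300)$ also gives
$$V''\ge-2\kappa,\qquad(V+\log\cosh\theta\,\cdot)''\ge\kappa,\qquad\frac{V'(s+t)-V'(s-t)}{2t}\ge\kappa\ \text{ if }|s|\ge0.9M.\tag{2.3}$$

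We will use the Hamiltonians
$$\mathcal H(\psi)=\tfrac12\sum_{u\sim v}(\psi_u-\psi_v)^2+\sum_v\big[V(\psi_v)+\omega_v\log\cosh\theta\psi_v-b_v\psi_v\big],\tag{2.4}$$
with weights $0\le\omega\le2$ and fields $|b|\le3\theta$. Holley's criterion applies to them: if $\partial_v\mathcal H_1\le\partial_v\mathcal H_2$ for all $v$ and $\psi$, then the first measure dominates the second.

### 2.2. Tail bounds

**Lemma 2.1.** *Consider (2.4) in a box with boundary value $M$, or a tempered Gibbs state of (1.1). Each of $\psi,-\psi$ is dominated by a field $Y$ with*
$$\mathbb EY_v\le5M+2\max_{|w-v|\le\ell}|Gb(w)|,\qquad\mathbb Ee^{\langle f,Y-\mathbb EY\rangle}\le e^{\langle f,Gf\rangle/2}.$$

*Proof.* Let $V_c$ be even with $V_c''=\max(V'',\kappa)$, so that $|V_c'-V'|\le2\kappa M$. Let $Y$ have potential $V_c$ and field $b+2\kappa M$. It dominates $\psi$, and the second bound follows from the Brascamp–Lieb inequality [BL].

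Where $\mathbb EY_v>M$, concentration and $\mathbb E\,\partial_v\mathcal H=0$ show that $y=\mathbb EY-Gb-3M$ satisfies $(-\Delta+\kappa)y\le0$. Elsewhere $y\le|Gb|\le6\xi$. The maximum principle gives the first bound. For a tempered state, apply this in a large box; the contribution of the boundary values tends to zero. ∎

Consequently, at $k$ given sites at mutual distances at least $\ell$, the field exceeds $\xi^2$ in absolute value with probability at most $e^{-\xi k}$. Under $\mu$, it exceeds $10M$ with probability at most $e^{-cM^2k}$.

### 2.3. A Peierls estimate

For a sign $\sigma$, let $d_\sigma(a)=(a-\sigma M)^2+\xi^2V(a)$. Given a small constant $\delta$, a box is *$\sigma$-clean* if the sum of $d_\sigma(\psi_v)$ over it is at most $\delta M^2\xi^3$. By convention, a box containing a sub-box of side $\xi$ on which $\omega\ge1$ is never minus-clean. A box that is clean for neither sign is *unclean*.

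We say that (2.4) is of *plus type* if
$$b=\omega\,\theta\tanh\theta M+\hat b,\qquad\hat b=\sum_Qp_Q\hat b_Q,\qquad p_Q\ge0,\qquad\sum_Qp_Q1_Q\le\omega,\qquad\|\hat b_Q\|_*^2\le2\delta_1M^2\xi.$$

Let $K$ be a finite set of sites, with collar $\mathcal C=\{0<\operatorname{dist}(\cdot,K)\le\ell\}$. Let $Z^\eta$ be the partition function on $\{\operatorname{dist}(\cdot,K)<\ell\}$ with boundary values $\eta$. We assume the following.

- $K$ contains $n$ boxes with sides in $[\ell,10^4\ell]$ and bounded overlap, and its $3\ell$-neighborhood has volume at most $Cn\ell^3$.
- The signs $\sigma,\sigma'$ are constant on each component of $\mathcal C$, and $g$ is a function on $K\cup\mathcal C$ equal to $\sigma'M$ on $\mathcal C$.
- Either $\omega=b=0$, or the model is of plus type, $\delta=\delta_2$, $g\equiv M$, and $\sigma=+1$ on $\mathcal C\cap\operatorname{supp}\omega$.

**Lemma 2.2.** *Let $\mathcal A$ be the event that all $n$ boxes are unclean and $\sum_{\mathcal C}d_{\sigma(v)}(\psi_v)\le Y$. If $E(g)$ is the energy (1.1) of $g$, then*
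$$\log\frac{Z^\eta(\mathcal A)}{Z^{\sigma\sigma'\eta}}\le-c\delta nM^2\xi+\frac{CY}{A\xi^2}+CE(g).$$
*This also holds for horizontal slabs in a torus whose width is large compared with their thickness.*

*Proof.* Write the site terms as $U_v(\psi_v)-\hat b_v\psi_v$, where $U_v=V+\omega_vV_1$ and $V_1$ is $\log\cosh\theta a$ minus its tangent at $M$. Then (2.2) holds for $U_v$, and $(a-M)^2\le C\xi^2(V+V_1)(a)$.

Let $\psi$ have the law conditioned on $\mathcal A$. Talagrand's inequality [Ta] bounds relative entropy with respect to a Gaussian measure from below by half the squared Cameron–Martin transport cost. So we can write $\psi=u+X$, with $X$ a Dirichlet free field and $u=\eta$ on the boundary, in such a way that
$$-\log\big(Z^\eta(\mathcal A)/Z_0\big)\ge\mathbb E\Big[\tfrac12\sum|\nabla u|^2+\sum U_v(\psi_v)-\langle\hat b,u\rangle\Big].$$
Here $Z_0$ is the free partition function. For any $u'$ with boundary values $\sigma\sigma'\eta$ and an independent free field $X'$, Jensen's inequality gives
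$$-\log\big(Z^{\sigma\sigma'\eta}/Z_0\big)\le\tfrac12\sum|\nabla u'|^2+\mathbb E\sum U_v(u'_v+X_v')-\langle\hat b,u'\rangle.$$

Choose uniformly one of $cA$ disjoint shells $S\subset\mathcal C$ of thickness $O(\xi)$ around $K$. Let $\rho\in[0,1]$ vanish on the inner side of $S$ and equal one on the outer side, with $|\nabla\rho|^2+|\Delta\rho|\le C\kappa1_S$. Put $w=\sigma u-M$. Take $u'=g$ on $K$ and $u'=\sigma'(M+\rho w)$ on $\mathcal C$. Define
$$\mathcal D=\tfrac12\sum_{v\sim v'}(1-\rho_v\rho_{v'})(u_v-u_{v'})^2+\tfrac12\sum_{\rho_v=0}U_v(u_v).$$

We compare the three kinds of terms. For the gradients, use
$$\sum|\nabla(\rho w)|^2=\sum_{v\sim v'}\rho_v\rho_{v'}(w_v-w_{v'})^2-\sum w^2\rho\Delta\rho.$$
For the potentials, use (2.2) with $\eta=1$ on the inner side of $S$, (2.1)–(2.2) on $S$, and (2.2) with $\eta=1/A$ on the outer side. For the field, note that $u-u'=(1-\rho)(u-M)$ on $\operatorname{supp}\omega$. Duality and Young's inequality then give
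$$|\langle\hat b,u-u'\rangle|\le\tfrac12\mathcal D+C\delta_1nM^2\xi+C\kappa\sum_Sw^2.$$
The free fields have bounded fourth moments. Averaging over $S$, the logarithm in the lemma is therefore at most
$$-\tfrac12\mathbb E\mathcal D+C\delta_1nM^2\xi+CA^6n\xi+CY/(A\xi^2)+CE(g).$$

Suppose that $u$ has energy $\mathcal E\le cM^2\xi$ in one of the boxes. By Poincaré's inequality and (2.1), on each sub-box of side $\xi$ the function $u$ is close to $M$ or to $-M$. The squared $\ell^2$ error is at most $C\xi^2$ times the energy of the sub-box. Overlapping sub-boxes have the same sign, and this sign is plus where $\omega\ge1$. Hence, for one sign $\sigma_0$,
$$\sum d_{\sigma_0}(\psi_v)\le C\xi^2\mathcal E+C\sum(1+X_v^4).$$
Since all the boxes are unclean, $\mathbb E\mathcal D\ge c\delta nM^2\xi-CA^3n\xi$. The lemma follows, as $M\ge A^{10}$ and $\delta_1\ll\delta_2$. ∎

## 3. A priori regularity estimates for the interface

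### 3.1. Stacks and noisy observations

Let $L_{k+1}=\lceil L_k^{3/2}\rceil$ and $H_k=L_k^2$. Divide space into vertical *columns* of width $1000\ell$, indexed by $x\in\mathbb Z^2$. Divide each column into *cells* of height $A^3\ell$, so that cells are indexed by $\mathbb Z^3$. Write $B(x,r)$ for the square of radius $r$ in $\mathbb Z^2$.

Fix $L=L_{k_1}$ and a very large multiple $D$ of $4\ell$. All estimates will be uniform in these two parameters. Put $\Lambda=B(0,L)$ and $\Lambda^+=B(0,10L)$.

For $x\in\Lambda^+$, let $h_x$ be independent uniform integers in $[-D/2,D/2)$. The *stack* $x$ consists of the cubes of the grid $\ell\mathbb Z^3$ in column $x$ with heights in $[-D,D]$, all translated by $h_xe$. The *fixed cubes* are all the grid cubes except those over $\Lambda^+$ with heights in $[-D/4,D/4]$. Every site is covered once or twice.

Let $\psi\sim\mu$ be independent of $h$. For each cube $Q$ and each $v\in Q$, independently draw $b_Q(v)\in\{\pm\theta\}$ with mean $\theta\tanh\theta\psi_v$. The likelihood of the *data* $b_Q$ is proportional to $e^{-O_Q(\psi)}$, where
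$$O_Q(\psi)=\sum_{v\in Q}\big[\log\cosh\theta\psi_v-b_Q(v)\psi_v\big].$$
The cube has *label* $\sigma$ if $\|b_Q-\sigma\theta\tanh\theta M\|_*^2\le\delta_1M^2\xi$. It is *noisy* if $\|b_Q-\theta\tanh\theta\psi\|_*^2>\delta_0M^2\xi$.

The last squared norm has conditional mean at most $C\theta^2\ell^3$. So, given $(\psi,h)$, cubes are noisy independently, each with probability at most $CA^3/M^2$. In this section we take $\delta=\delta_0$. A cube that is not noisy and lies in a $\sigma$-clean box then has label $\sigma$.

### 3.2. Defects

The *layers* of column $x$ are the boxes of vertical extent $[j\ell,(j+3)\ell]$, $j\in\mathbb Z$, over the block $B(x,1)$. We use the following terms.

- A cell is *dirty* if a noisy cube, or an unclean layer of its column, lies within $10\ell$ of it.
- A *defect* is a dirty cell for which some neighboring column has no dirty cell within vertical distance $3$.
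- A *double* is a pair of dirty cells in one column at distance at least $10$.
- $\Gamma$ is the union of the infinite components of dirty cells, where cells at distance at most $3$ are adjacent.

**Lemma 3.1.** *Prescribe $n$ defects or doubles at mutual distances at least $10$, each double being also horizontally at distance at least $10$ from the others. They all occur with probability at most $\varepsilon^n$.*

*Proof.* A given cell is near a noisy cube with probability at most $CA^6/M^2$. By the pigeonhole principle, we may therefore assume that no noisy cubes are involved and that the blocks $B(x,1)$ belong to a single tiling.

We use the chessboard estimate [FILS]. If $E_B$ depends only on the field above the block $B$, then
$$\mu\Big(\bigcap_BE_B\Big)\le\prod_B\limsup_{N\to\infty}\mu\big(E_B\text{ reflected to all blocks of an }N\times N\text{ array}\big)^{1/N^2}.$$
This holds directly in infinite volume. Indeed, a strip event defines an operator $S$ on the Hilbert space of reflection positivity, and $\langle F,(SS^*)^nF\rangle\le\|F\|_\infty^2\langle1,(SS^*)^n1\rangle$. Iterating the Schwarz inequality bounds $\|S\|$ by the increasing limit of $\langle1,(SS^*)^n1\rangle^{1/2n}$. One applies this in the two horizontal directions in turn.

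A *run* is a maximal set of unclean layers of a column whose indices have gaps at most $10$. It *changes sign* if the clean layers at its two ends have opposite signs. It is *simple* if it changes sign and has length at most $A^3$.

Prescribe some runs in one column, of total length $r$, together with the signs at their ends. Assume that the number of sign changes is even, or that one of them is not simple. We claim that the chessboard factor of this event is at most $e^{-crM^2\xi}$.

We may intersect the event with a bound on $|\psi|$ over the relevant heights, and remove this bound at the end. Condition on the field outside the array. Making the lateral boundary periodic costs a factor $e^{O(N)}$, by boundedness in the numerator and Jensen's inequality in the denominator.

Now apply Lemma 2.2 to the slabs occupied by the runs, with $g$ constant on each slab, and flip the field above each run that changes sign. If the number of flips is even, the top boundary condition is preserved. If it is odd, omit the flip at a run of length greater than $A^3$, and let $g$ interpolate linearly between $\pm M$ over a height $\xi$ there. This costs $CA^2M^2\xi$ per block, which is less than half the gain. The claim follows.

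The same argument shows that runs are almost surely finite. Consider $r$ consecutive layers with no ten consecutive clean ones, and collars with $\sum d_+\le\sqrt r$. This event has chessboard factor at most $e^{-cr+C\sqrt r}$, and the collar condition holds with probability tending to one by Lemma 2.1.

A simple run forces an unclean layer at nearby heights in each neighboring column, since the blocks overlap. So each defect marks a layer of a run that is not simple. Each double marks two layers, and we can meet the assumption of the claim by discarding at most one simple run, which contains only one of them. There are $CA^3$ choices for each marked layer, and $C^r$ choices of runs of total length $r$ through them. Summing gives the lemma. ∎

### 3.3. Vertical oscillations

A *$k$-tall pair at $x$* is a pair of cells of $\Gamma$ over $B(x,20L_k)$ whose heights differ by more than $10H_k$.

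**Proposition 3.2.** *Suppose that the squares $B(x_i,400L_{k_i})$ are disjoint. Prescribed pairs of cells are $k_i$-tall pairs at $x_i$, for all $i$, with probability at most $\prod_i\varepsilon^{2^{k_i}}$.*

*Proof.* Let $\|(x,z)\|_k=\max(|x|/L_k,|z|/H_k)$. Let $\mathcal D_0$ be the set of cells within $\|\cdot\|_0$-distance $200$ of a defect. Put $c\in\mathcal D_{k+1}$ if, within $\|\cdot\|_{k+1}$-distance $200$ of $c$, there are two cells of $\mathcal D_k$ at $\|\cdot\|_k$-distance more than $1000$.

We first show that $\Gamma$ can be continued horizontally.

*Claim.* Let $c\in\Gamma\setminus\mathcal D_k$, and let $y$ be a column within $50L_k$ of $c$. Then some cell of $\Gamma$ is within $H_k$ of $c$ vertically and within $L_k/10$ of $y$ horizontally. For $k\ge1$, the latter bound improves to $L_{k-1}/10$ for all $y$ outside one exceptional square of radius $2000L_{k-1}$.

For $k=0$, move one column at a time; no defect is encountered. Now let $c\notin\mathcal D_{k+1}$. All nearby cells of $\mathcal D_k$ are within $\|\cdot\|_k$-distance $1000$ of one cell $p$. Center the exceptional square at the column of $p$.

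Follow $\Gamma$ from $c$ until the $\|\cdot\|_k$-distance to $p$ is at least $10^4$. If we are still over the exceptional square, we are vertically far from $p$, and at most $100$ uses of the level-$k$ claim take us out of it. Then move to $y$, going around the square, in $CL_{k+1}/L_k$ further steps. If $y$ is inside the square, stop at its edge. The height changes by at most $CL_{k+1}L_k\le H_{k+1}$. This proves the claim.

Consider a $k$-tall pair at $x$ with neither cell in $\mathcal D_k$. If $k=0$, the claim produces a double in column $x$. If $k\ge1$, it produces $(k-1)$-tall pairs at two points of $B(x,L_k)$ that are at least $L_k/2$ apart.

Unfolding this recursion and the definition of $\mathcal D_k$, each $k$-tall pair has a witness made of $2^k$ defects or doubles. These lie over $B(x,250L_k)$ and are separated as in Lemma 3.1. The number $N_k$ of possible witnesses for a given pair satisfies $N_k\le L_k^CN_{k-1}^2$, so $N_k\le L_0^{C2^k}$. Lemma 3.1 concludes the proof. ∎

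## 4. The effective law of the heights

### 4.1. Exploring the interface

Let $\mathfrak B$ be a box, chosen very large after $D$. A cube is *good* if it lies in $\mathfrak B$, has a label, and shares that label with every cube touching it. Otherwise it is *bad*.

Let $\gamma$ be the set of bad cubes joined to infinity by a chain of bad cubes with steps at most $100\ell$. The *observed* cubes are those within $100\ell$ of $\gamma$, together with the cubes touching them. The event that $\gamma$ takes a given value depends only on the positions of the cubes and on the data of the observed ones. Hence, given $h$ and the observed data, $\psi$ is a Gibbs field for (2.4), with $\omega=\sum1_Q$ and $b=\sum b_Q$ summed over the observed cubes.

We will move cubes vertically, together with their data. For $t\in[0,1]$, a cube at $Q+te$ contributes $(1-t)O_Q+tO_{Q+e}$ to the Hamiltonian. We write $D_Q=O_{Q+e}-O_Q$.

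A family of cubes with data and with $\omega\le2$ is a *screen* if it is connected by steps of at most $2\ell$, and there are bounded sets $\Omega^\pm$ such that:

- $\Omega^+$ and $\Omega^-$ are at distance at least $10\ell$;
- $\omega\ge1$ outside $\Omega^+\cup\Omega^-$;
- every cube of the family within $10\ell$ of $\Omega^\sigma$ has label $\sigma$.

The observed cubes form a screen. To see this, recall that each component of the complement of a closed connected subset of $\mathbb R^3$ has connected boundary. Apply this to the $50\ell$-neighborhood of $\gamma$. In each complementary component, the points within $100\ell$ of $\gamma$ form a connected set. All cubes meeting this set are good, so they have a common label $\sigma$. Put in $\Omega^\sigma$ the points of the component that are farther than $99\ell$ from $\gamma$.

By (2.3), the potentials of a screen are uniformly convex outside a finite set. The screen therefore has a unique Gibbs measure $\nu$ with polynomially bounded second moments, and $\nu$ is the limit of the finite-volume measures with boundary value $M$. Indeed, a bounded local tilt makes all potentials uniformly convex. After this tilt, the difference of the means under two ordered boundary conditions is a subsolution of $-\Delta+\kappa$. Since $\mu$ is tempered, $\nu$ is the conditional law of $\psi$.

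### 4.2. Covariance estimates

Let $\tau$ be translation by $e$, and $\partial=\tau-1$. A cube is *tame* if $\|Gb_Q\|_\infty\le AM$ and $\|\partial Gb_Q\|_\infty\le AM/\xi$. A pair of cubes from different stacks is *tame* if
$$\sup_k|\langle\partial b_Q,G\tau^k\partial b_{Q'}\rangle|\le A^4M^2/\xi+\xi^{-1/3}.$$

**Lemma 4.1.** *If $|\psi|\le10M$ on the cubes concerned, then a cube or a pair is tame with conditional probability at least $1-\xi^{-1}$.*

*Proof.* Split $b_Q$ into its conditional mean, bounded by $10\theta^2M$, and a centered part. The means contribute at most $CM$, $CM/\xi$ and $CA^3M^2/\xi$ to the three quantities, since $\|\partial^*G\partial\|\le1$.

Apply Hoeffding's inequality to the centered parts, treating one cube at a time in the case of a pair. The variance proxies are $C/\xi$, $C/\xi^2$ and $CA^3/\xi$. Only $\xi^C$ sites and values of $k$ need to be considered, by the decay of $G$. ∎

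The next proposition is proved in Section 7.

**Proposition 4.2.** *The following hold for the measure $\nu$ of any screen.*

*(a) If $\operatorname{dist}(Q,Q')\ge d\ell$ with $d\ge100$, then $|\operatorname{Cov}_\nu(D_Q,D_{Q'})|\le\xi^Ce^{-cAd}$. Up to a factor depending on $f$, the same bound holds with $D_Q$ replaced by a bounded local function $f$ supported at that distance from $Q'$. Both bounds hold uniformly in large finite volumes.*

*(b) If the pair $Q,Q'$ is tame, and so is every cube within $5\ell$ of either, then*
$$|\operatorname{Cov}_\nu(D_Q,D_{Q'})|\le\zeta:=A^CM^2/\xi+C\xi^{-1/3}.$$

### 4.3. A local expansion

Let $\mathcal F_0$ be generated by the following information:

- the indices of the cubes in $\gamma$ and of the observed cubes, and the observed data, all recorded relative to the stacks;
- the values of $h$ outside $\Lambda$;
- the integers $\lfloor(h_x-h_y)/W'\rfloor$ for all ordered pairs of stacks with $|x-y|=1$.

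Choose an $\mathcal F_0$-measurable $h^0$ that is compatible with the last two items, and put $u=h-h^0$. Then $u$ vanishes outside $\Lambda$ and is $W'$-Lipschitz. Let $n_x$ be the number of observed cubes in stack $x$.

Let $\mathcal G\in\mathcal F_0$ be the event that every compatible $h$ takes values in $[-D/2,D/2)$ and places no observed cube over $\Lambda^+$ at absolute height in $[D/20,3D]$. Since $W'$ divides $\ell$, the recorded integers determine which stack cubes touch and which are within $100\ell$ of each other. On $\mathcal G$, the exploration is therefore the same for all compatible $h$. It follows that
$$\mathbb P(u\mid\mathcal F_0)\propto e^{\mathcal L(u)}1\{h^0+u\text{ is compatible}\}.\tag{4.1}$$
Here $e^{\mathcal L(u)}$ is the likelihood of the observed stack data, given the data of the observed fixed cubes, when the stacks are at $h^0+u$.

Call $x$ *regular* if $n_y\le C'A^3$ for all $y\in B(x,2L_0)$, and all observed stack cubes and pairs over this square are tame.

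**Proposition 4.3.** *On $\mathcal G$, there are $\mathcal F_0$-measurable numbers $a_x$ and functions $\Phi_{x,k}$, $\mathcal R$ such that*
$$\mathcal L(u)=\text{const}+\sum_xa_xu_x+\sum_{x\in B(0,2L)}\sum_{k=0}^{k_1}\Phi_{x,k}(u)+\mathcal R(u).$$
*The function $\Phi_{x,k}$ depends only on the gradients of $u$ in $B(x,L_k)$. Its oscillation is at most $n_x\xi^Ce^{-cAL_{k-1}}$ if $k\ge1$, and at most $\varepsilon$ if $k=0$ and $x$ is regular. Moreover, $|\mathcal R|\le\max_xn_x\,\xi^Ce^{-cAL}$.*

*Proof.* **Locality of increments.** Call $w$ *admissible* if it is $10W'$-Lipschitz and vanishes outside $B(0,9L)$. Shifting the stacks by an admissible $w$ again gives a screen. To see this, shift column $x$ by $w_x$ at heights in $[-D/10,D/10]$, and let the shift decrease linearly to zero at heights $\pm2D$. This homeomorphism changes distances below $200\ell$ by $O(W')$, and we apply it to $\Omega^\pm$.

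For $x\in B(0,5L)$ and integer-valued $w$, define
$$I_x(w)=\mathcal L(w+1_x)-\mathcal L(w)=-\int_0^1\sum_{Q\text{ observed in stack }x}\nu_{w+t1_x}(D_Q)\,dt.$$
Suppose that $w-w'$ equals a constant $j$ on $B(x,r)$. Translating the whole screen of $w'$ by $j$, including its fixed cubes, does not change $I_x(w')$.

Now interpolate linearly between the two screens. The stacks in $B(x,r)$ do not move. The derivative of $\nu(D_Q)$ is minus the sum of $\operatorname{Cov}(D_Q,D_{Q'})$ times the displacement of $Q'$. Stack $y$ moves by at most $CW'|x-y|$. The fixed cubes move by at most $CW'L$ and are at distance more than $L\ell$ from $Q$. Proposition 4.2 gives
$$|I_x(w)-I_x(w')|\le\begin{cases}n_x\xi^Ce^{-cAr}&\text{if }L_0\le r\le L,\\ C'A^6\zeta&\text{if }r=0\text{ and }x\text{ is regular.}\end{cases}\tag{4.2}$$
If $C_0$ is large, then $A^6\zeta\to0$.

For a $3W'$-Lipschitz function $f$, let $I^r_x(f)$ be $I_x$ evaluated at a fixed admissible extension of $(f-f_x)|_{B(x,r)}$.

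**Raising level sets.** Let $K=2W'(L+1)$. Let $v\le0$ be an integer-valued $2W'$-Lipschitz function, with minimum $-K$ attained on all of $B(0,3L)$, that vanishes outside $B(0,5L)$. Pass from $v$ to $u$ one level at a time. At level $i$, raise by one, in lexicographic order, the sites with $v_x<i\le u_x$.

If $x\notin B(0,2L)$, the configuration in $B(x,L)$ at the time $x$ is raised does not depend on $u$. By (4.2), the increment is a constant up to an error that we put in $\mathcal R$.

Let $x\in B(0,2L)$, and let $\pi^x$ equal $0$ at sites preceding $x$ and $-1$ elsewhere. When $x$ is raised to level $i=u_x-j$, the configuration in $B(x,L)$ is $i+\min(u-u_x+j,\pi^x)$. Define
$$a_x=I_x^L(\pi^x),\qquad\Psi_x^r(u)=\sum_{j\ge0}\big[I^r_x(\min(u-u_x+j,\pi^x))-I^r_x(\pi^x)\big].$$
The terms with $j\ge W'r$ vanish, and $x$ is raised $u_x+K\ge W'L$ times. Its total contribution is therefore $(u_x+K)a_x+\Psi^L_x(u)$, again up to an error that we put in $\mathcal R$.

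Set $\Phi_{x,0}=\Psi_x^{L_0}$ and $\Phi_{x,k}=\Psi_x^{L_k}-\Psi_x^{L_{k-1}}$. All the stated bounds follow from (4.2). ∎

## 5. Delocalization of the heights

The goal of this section is the following.

**Proposition 5.1.** *For every $K$, the probability that an observed cube lies within distance $K$ of the origin can be made arbitrarily small by taking $L$, then $D$, then $\mathfrak B$ large.*

Every bad cube inside $\mathfrak B$ meets a dirty cell. So, with probability tending to one as $\mathfrak B\uparrow\mathbb Z^3$, all observed cubes over $\Lambda^+$ at heights in $[-4D,4D]$ are within one cell of $\Gamma$. Until the end of Section 5.3, all events are intersected with this event and with $\mathcal G$.

### 5.1. From integer heights to sparse charges

We add auxiliary randomness and reveal information in three steps.

**Real heights.** For $x\in\Lambda$, add to $u_x$ an independent variable with density proportional to $e^{a_xt}$ on $[0,1)$. Call the result $\tilde u_x$, and set $\tilde u=0$ outside $\Lambda$. In the density of $\tilde u$, the linear term becomes $\langle a,\tilde u\rangle$.

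**Smooth edge weights.** Let $q(t)\propto e^{-1/(1-t^2)}$ on $(-1,1)$. For each nearest-neighbor edge $f$ meeting $\Lambda$, reveal $o_f=\nabla_f\tilde u-W\chi_f$, where the $\chi_f$ are i.i.d. with density $q$. This multiplies the density by $\prod_fq((\nabla_f\tilde u-o_f)/W)$.

**Seeds.** Call $x$ a *seed of level $0$* if one of the compatibility constraints between $x$ and its neighbors can fail on the support of this product. This requires some $h_x-h_y$ with $|x-y|=1$ to be within $4W+4$ of $W'\mathbb Z$.

Next, following Edwards and Sokal [ES], take independent uniform variables $U_{x,k}$ and reveal whether
$$U_{x,k}\le\exp\big(\min\Phi_{x,k}-\Phi_{x,k}(u)\big).$$
If this holds, $\Phi_{x,k}$ disappears from the density. If it fails, call $x$ a *seed of level $k$*; this requires $U_{x,k}>1-\operatorname{osc}\Phi_{x,k}$. We remove $\mathcal R$ in the same way and abandon the construction if that fails.

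For each seed $x$ of level $k$, reveal the fractional part of $\tilde u_x$ and the gradients of $\tilde u$ in $B(x,L_k)$. The corresponding factor in the density becomes constant. We call the square $B(x,L_k)$ *rigid* and the site $x$ a *charge*. An edge meeting $\Lambda$ is *free* if it lies in no rigid square.

The conditional density of $\tilde u$ is now proportional to
$$e^{\langle a,\tilde u\rangle}\prod_{f\text{ free}}q\big((\nabla_f\tilde u-o_f)/W\big).\tag{5.1}$$
The reference measure is Haar measure on a coset of the group of functions that vanish outside $\Lambda$, are constant on each rigid square, and are integers at the charges. All later steps preserve this form, and they leave the gradients on free edges unchanged.

### 5.2. Erasing a cluster of charges

Let $\mathsf d$ be the graph distance in which only free edges have positive length. Let $B=B(x,\rho)\subset\Lambda$ be centered at a charge. Define
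$$\phi=\min\big\{1,\ 4\,\mathsf d(\cdot,B(x,\rho-1)^c)/\rho\big\},$$
and suppose that $\phi=1$ at every charge in $B$. An *attempt* on $B$ is the following procedure.

Reveal $\tilde u|_B$ modulo the span of $1$ and $\phi$. Let $s$ be the difference between the values of $\tilde u$ at $x$ and at a fixed corner of $B$. Then $w=\tilde u-s\phi$ has known gradients in $B$. The density factors as $F(w)g(s)$, where $F$ is (5.1) with $B$ made rigid. The charges in $B$ impose the single condition that $s+w_x$ lies in a known translate of $\mathbb Z$.

1. Reveal the interval $I=s-m\upsilon_1+[0,m]$, with $\upsilon_1$ uniform on $[0,1]$. Write $g(t)=g_0e^{\alpha t}\tilde g(t)$, where $\log\tilde g$ and its derivative vanish at the center of $I$. Fail unless this is possible with $|\log\tilde g|\le1/m$ on $I$.
2. Reveal $s'=s-\upsilon_2$, where $\upsilon_2$ has density proportional to $e^{-\alpha t}$ on $[0,1)$. Fail unless $[s',s'+1)\subset I$.
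3. With $\upsilon_3$ uniform on $[0,1]$, succeed if $\upsilon_3\le e^{-1/m}/\tilde g(s)$, and fail otherwise.

On success, the density of $(w,s)$ is proportional to $F(w)1\{s\in[s',s'+1)\}$. For each $w$, exactly one value of $s$ in this interval is allowed. Hence $w$ has density $F$, with no charge left in $B$. We forget $s$ and replace $\tilde u$ by $w+s'\phi$, which changes each value by at most one.

On failure, we reveal $s$, and the charges remain. In both cases $B$ becomes rigid.

We now give conditions that guarantee success. Consider the event
$$\min_{f\subset B}(1-|\chi_f|)\ge\rho^{-1/2},\qquad\sum_{f\subset B}(1-|\chi_f|)^{-3}\le C\rho^2.\tag{5.2}$$
The summands have all moments, so (5.2) fails with probability at most $C_p\rho^{-p}$ for every $p$. Since $|\nabla\phi|\le4/\rho$, it implies $|(\log g)''|\le CW^{-2}=Cm^{-4}$ on $[s-m,s+m]$. The attempt then succeeds provided that
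$$\upsilon_1\in[1/m,1-1/m]\quad\text{and}\quad\upsilon_3\le1-2/m.\tag{5.3}$$
This last event involves only fresh randomness, and it fails with probability at most $4/m$.

### 5.3. The multi-scale scheme

Let $\mathcal S_0$ be the set of seeds of level $0$. At *stage $k$*, split $\mathcal S_k$ into components by joining points at distance at most $L_{k+1}$. A component is *small* if its diameter is at most $2000L_k$.

For each small component, choose a center $x$ in it. Make attempts on $B(x,\rho)$ for $\rho=2^j10^4L_k\le L_k^{5/4}$, $j=0,1,\dots$, until one succeeds. Stop if the square would leave $\Lambda$ or meet the square of a seed of level above $k$.

Let $\mathcal S_{k+1}$ consist of the seeds of level $k+1$ and the points of all components without a success. The next lemma shows that these attempts are well defined.

**Lemma 5.2.** *A path whose endpoints are at distance $d\ge L_k$ has at least $d/2$ edges outside the successful squares of the stages before $k$.*

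*Proof.* Let $\lambda_k$ be the best constant in place of $1/2$, so $\lambda_0=1$. The successful squares of stage $k$ have radius at most $L_k^{5/4}$ and are at least $L_{k+1}/2$ apart.

Follow the path, and whenever it meets one of these squares, skip to its last visit there. All remaining pieces, except the first and the last, have displacement at least $L_{k+1}/2$. Applying the definition of $\lambda_k$ to the pieces gives $\lambda_{k+1}\ge\lambda_k(1-CL_k^{-1/4})$. The product of these factors exceeds $1/2$ when $L_0$ is large. ∎

By induction, at the start of stage $k$ every rigid square is of one of three kinds. It lies in a successful square of an earlier stage, or it lies in $B(y,L_k)$ for some $y\in\mathcal S_k$, or it is the square of a seed of higher level. Every charge is in $\mathcal S_k$ or is a seed of higher level.

During an attempt, therefore, only squares of the first kind meet $B(x,\rho)\setminus B(x,\rho/2)$. By Lemma 5.2, $\phi=1$ on $B(x,\rho/2)$, and this square contains all the charges of $B(x,\rho)$.

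**Lemma 5.3.** *Let $B(x,20L_k)\subset\Lambda$, and let $I$ be an interval of at most $L_k^5$ cell heights. With probability at most $L_k^{-10}$, all of the following hold: $x\in\mathcal S_k$; the cells of $\Gamma$ over $B(x,20L_k)$ have heights in $I$; and for no $j>k$ is there a seed of level $j$ within $10L_j$ of $x$.*

*Proof.* We grow a binary tree of nodes $(y,j)$ with $y\in\mathcal S_j$, starting from $(x,k)$.

If there is a $j$-tall pair at $y$, we record it and call the node a leaf of type 1. Otherwise we record an interval of $10H_j+1$ heights that contains $\Gamma$ over $B(y,20L_j)$. In that case $n_z\le CA^3H_j$ for $z\in B(y,10L_j)$. The node is then a leaf if one of the following occurs, the number giving its type.

2. $U_{z,j}>1-L_j^{-P-3}$ for some $z\in B(y,10L_j)$.
3. $j\ge1$, and for some possible center in $B(y,L_j)$, condition (5.3) fails at every radius of stage $j-1$.
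4. $j\ge1$, and (5.2) fails for some such center and radius.
5. $j=0$, and $h_y-h_z$ is within $4W+4$ of $W'\mathbb Z$ for some $z$ with $|y-z|=1$.
6. $j=0$, and some stack cube or pair over $B(y,2L_0)$, within one cell of the recorded interval, is not tame.

By Proposition 4.3, every node of level $0$ is a leaf. For the same reason, a node $(y,j)$ that is not a leaf has no seed of level $j$ within $10L_j$. Its ancestors, and the hypothesis on the root, exclude nearby seeds of higher level.

If the component of such a $y$ at stage $j-1$ were small, one of its attempts would have succeeded. So it is not small, and there is $y'\in\mathcal S_{j-1}$ with $1000L_{j-1}<|y-y'|\le2L_j$. We take $(y,j-1)$ and $(y',j-1)$ as the children. The squares $B(y,400L_j)$ of distinct leaves are disjoint.

Fix a tree together with its records and leaf types. For each type, the events of that type all occur with probability at most $\prod L_j^{-P}$, where the product is over the leaves of that type. For type 1 this is Proposition 3.2. For types 2–5 it follows from independence, by taking $L_0$, then $m$, then $W'$ large; here we use that stage $j-1$ has at least $c\log L_j$ radii. For type 6 it follows from Lemmas 2.1 and 4.1.

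Taking the geometric mean of the six bounds, the tree has probability at most $\prod_{\text{leaves}}L_j^{-P/6}$.

At a node of level $j$, there are at most $L_j^C$ choices for the record and the children, since the heights are confined to the interval of the parent. The total weight $Z_j$ of the trees rooted at level $j$ thus satisfies
$$Z_j\le L_j^{C-P/6}+L_j^CZ_{j-1}^2,\qquad Z_{-1}=0.$$
For $P$ large, this gives $Z_j\le L_j^{-P/12}$. ∎

### 5.4. Concluding the proof of Proposition 5.1

Suppose that an observed cube lies within $K$ of the origin. For large $\mathfrak B$, the set $\Gamma$ then meets a fixed finite set of cells, except with small probability. We exclude three further events, whose probabilities are small when $k_0$, and then $k_1$, are large.

First, we may assume that for all $k\ge k_0$, the cells of $\Gamma$ over $B(0,L_k)$ have absolute height at most $20H_k$. Otherwise, for some $j\ge k_0$, there is a $j$-tall pair at the origin with absolute heights at most $20H_{j+1}$. By Proposition 3.2, this has probability at most $C_K\sum_{j\ge k_0}L_j^C\varepsilon^{2^j}$. Given this height bound, $\mathcal G$ fails with probability tending to zero as $D\to\infty$, and $\max n_x\le CA^3L^3$.

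Second, put $k_2=k_1-2$. By Proposition 4.3, we may assume that $\mathcal R$ was removed and that there is no seed of level above $k_2$.

Third, we may assume that $\mathcal S_k\cap B(0,10L_{k+1})=\emptyset$ for $k_0\le k\le k_2$. To see this, apply Lemma 5.3 at the largest $k$ for which this fails, and sum over $x$ and $k$.

After stage $k_2-1$, the square $B(0,L_{k_2})$ contains no charge, and $\tilde u_0$ differs from $u_0$ by at most $k_0+1$. For $k\ge k_0$, no square of stage $k$ or later meets $B(0,L_{k+1})$. So Lemma 5.2 gives $\mathsf d(0,y)\ge|y|/2$ for $L_{k_0}\le|y|\le L_{k_2}$. Define
$$\phi(y)=\Big(1-\frac{\log(1+\mathsf d(0,y))}{\log(L_{k_2}/4)}\Big)_+.$$
This function is constant on rigid squares and vanishes at all charges. It satisfies $|\nabla\phi|\le C_{k_0}/((1+|y|)\log L_{k_2})$.

Reveal $\tilde u$ modulo multiples of $\phi$. Then $s=\tilde u_0$ has a density $g$ on $\mathbb R$. Fix $T$. The deterministic bound on $|\nabla\phi|$ has $\ell^2$ norm tending to zero as $k_1\to\infty$, and $(1-|\chi_f|)^{-1}$ has all moments. Hence, with probability tending to one, $|(\log g)''|\le T^{-2}$ on $[s-T,s+T]$. In that case $g\ge g(s)/2$ on one of the two halves of this interval, so $g(s)\le2/T$.

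On the other hand, an observed cube near the origin forces $s$ into an $\mathcal F_0$-measurable set. The Lebesgue measure of this set is bounded in terms of $K$, $k_0$ and $\xi$, because the stacks near the origin have boundedly many observed cubes and $u$ is Lipschitz. The remaining probability is therefore $O(1/T)$. Choosing $k_0$, then $T$, then $k_1$ large proves the proposition. ∎

## 6. Proofs of the main theorems

### 6.1. Proof of Theorem 1.3

Let $f$ be a bounded local function, and let $\nu$ be the measure of the observed screen. Then
$$\mu(f\circ\tau)-\mu(f)=\mathbb E[\nu(f\circ\tau)-\nu(f)].$$
Suppose that no observed cube is within $K$ of the origin. Translate the whole screen continuously by one unit. By Proposition 4.2(a), $|\nu(f\circ\tau)-\nu(f)|\le C_f\xi^Ce^{-cAK/\ell}$. Now apply Proposition 5.1 and let $K\to\infty$. ∎

### 6.2. Proof of Theorem 1.2

The potential is an $(M,\xi)$-double well with $\xi^{-2}=4\lambda M^2$, and $M^2/\xi=2\sqrt\lambda M^3$. Interface states are horizontally invariant and reflection positive. They are tempered by the comparison in Lemma 2.1. So Theorem 1.3 applies.

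For long-range order, consider a three-dimensional torus. The infrared bound [FSS] says that the covariance of the nonzero modes is at most $(-\Delta)^{-1}$. Integration by parts then gives $\mathbb E[\psi_0V'(\psi_0)]\ge0$. With Lebowitz's inequality $\mathbb E\psi_0^4\le3(\mathbb E\psi_0^2)^2$, this yields $\mathbb E\psi_0^2\ge M^2/3$. The nonzero modes contribute only $O(1)$ to $\mathbb E\psi_0^2$, so the zero mode is macroscopic. ∎

### 6.3. Proof of Theorem 1.1

**The field representation.** Given the spins $\sigma$, let $\psi$ be Gaussian with mean $\sqrt\beta RJ\sigma$ and covariance $R^2J$. This is the Hubbard–Stratonovich transformation. Given $\psi$, the free spins are independent with means $\tanh(\sqrt\beta\psi_v/R)$. The field $\psi$ has Hamiltonian (1.1) with
$$V(a)=\frac{a^2}{2R^2}-\log\cosh\frac{\sqrt\beta a}R+\text{const}.$$
Take $\xi=R/\sqrt{\beta-1}$, so that $T(a)=\beta\tanh^2(\sqrt\beta a/R)/(\beta-1)$. The minima of $V$ are at $\pm M$, with $M^2\sim3R^2(\beta-1)$ as $\beta\downarrow1$. In the range of part (a), $V$ satisfies the hypotheses of Theorem 1.3.

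Let $p$ denote the symbol of $-\Delta$. The infrared bound for $\psi$ bounds the Fourier transform of the spin two-point function by $\beta^{-1}(1+R^{-2}/p)$. Integrating gives $\beta_c\le1+CR^{-2}$.

**The magnetization vanishes.** For $v_3\ge0$, let $\bar v$ be the mirror image of $v$ in the plane $\{v_3=-\frac12\}$. Put $s_v=\sigma_v+\sigma_{\bar v}$ and $t_v=\sigma_v-\sigma_{\bar v}$. The reflection principle gives $J(u,v)\ge J(u,\bar v)$, so the model is ferromagnetic in $s$ and in $t$.

By Lebowitz's inequalities [Le1, MM], under Dobrushin boundary conditions in a mirror-symmetric volume, the moments of $t$ decrease with the volume and the moments of $s$ increase. In particular, $m(z)=\lim\langle t_{(x,z)}\rangle\ge0$ exists and does not depend on $x$. Likewise, all pair correlations of $\sigma$ have horizontally invariant limits.

Fix $z$. On $(\mathbb Z/N\mathbb Z)^2\times\mathbb Z$, with $N$ even and periodized couplings, freeze the spins outside the heights $[-H,H-1]$ to their Dobrushin values. Tilt this measure by $e^{\eta S}$, where $S=\sum_xt_{(x,z)}$ and $\eta>0$.

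Freezing also the spins within $\sqrt N$ of the planes $\{v_1=0\}$ and $\{v_2=0\}$ costs $e^{o(N^2)}$. Up to a factor $1+o(1)$, it produces the Dobrushin measure in a box. Convexity and Jensen's inequality therefore give
$$\eta\,\mathbb E_\eta S\ge\log\mathbb E_0e^{\eta S}\ge\eta\,m(z)N^2-o(N^2).$$
Let $N\to\infty$, then $H\to\infty$ and $\eta\downarrow0$, along subsequences. The limit has $\mathbb Et_{(0,z)}\ge m(z)$.

The field $\psi$ of this limit is a tempered, horizontally invariant Gibbs state of (1.1). It is reflection positive, since it is a limit of symmetric nearest-neighbor fields on even tori. By Theorem 1.3 it is translation invariant, and hence so is $\sigma$. Thus $m(z)=0$. Since $\langle s_v\rangle=0$ by symmetry, $\mu^\pm_{\beta,N}(\sigma_v)\to0$ for every $v$.

**Identifying the limit.** Let $\mu'$ be a limit point of $\mu^\pm_{\beta,N}$. Define $s,t$ with respect to any horizontal plane at half-integer height. Condition on $s$, and on the spins outside the largest sub-box of $\Lambda_N$ that is symmetric about this plane. The signs of $t$ then form a ferromagnet with nonnegative external fields.

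In its random-cluster representation, $\langle t_v\rangle/2$ is the probability that $v$ is connected to the ghost vertex. This tends to zero. Flipping all the other clusters shows that $\mu'$ is invariant under reflection in the plane. Hence $\mu'$ is invariant under translation by $2e$.

Raoufi [Ra] proved that, for summable, irreducible, translation-invariant ferromagnetic couplings on $\mathbb Z^d$, every translation-invariant Gibbs state is a mixture of $\mu^+$ and $\mu^-$. Apply this to a limit of averages of translates of $\mu'$. The pair correlations of $\mu'$ are periodic and are at most those of $\mu^+$, so they equal those of $\mu^+$.

Finally, Lebowitz [Le2] proved that for finite sets $X,Y$,
$$\mu^+(\sigma_X)-\mu'(\sigma_X)\ge|\mu^+(\sigma_Y)\mu'(\sigma_X\sigma_Y)-\mu'(\sigma_Y)\mu^+(\sigma_X\sigma_Y)|.$$
Taking $|X|=2$ shows that $\mu'(\sigma_Y)/\mu^+(\sigma_Y)$ depends only on the parity of $|Y|$. The ratio is $1$ for even $|Y|$ and $0$ for odd $|Y|$. This proves (a).

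**Rigidity.** Van Beijeren's argument [vB] uses only the monotonicity of $J$ under reflections. It shows that $\mu^\pm_{\beta,N}(\sigma_0)$ is at least the spontaneous magnetization of the model restricted to the plane $\{v_3=0\}$. The nearest-neighbor couplings are at least $cR^{-2}$, so this is positive for $\beta\ge CR^2$. Since $\mu^\pm_{\beta,N}(\sigma_{-e})=-\mu^\pm_{\beta,N}(\sigma_0)$, part (b) follows. ∎

## 7. Proofs of the covariance estimates

We now prove Proposition 4.2. Fix a screen, and work in a large box with boundary value $M$. For $i\in\ell\mathbb Z^3$, let $P_i$ be the box of side $20\ell$ centered at $i$. In this section $\delta=\delta_2$.

### 7.1. Screening

We first bound $\psi$ from below on $\Omega^+$ by a model of plus type.

Let $\phi=0$ within distance $1$ of $\Omega^+$, let $\phi=1$ beyond distance $5\ell$, and let $\Delta\phi=\kappa\phi$ in between. Define a field $\psi^+$ by making three changes in (2.4).

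- Raise $\omega$ to at least $1$ on $\Omega^-$.
- Keep the data of the cubes within $10\ell$ of $\Omega^+$, and give all the remaining weight the field $\theta\tanh\theta M$.
- Subtract the field $\xi^2\Delta\phi$ on $\{\phi=0\}$.

The last field is at most $\xi^2e^{-cA}$ and is supported where $\omega\ge1$. So the new model is of plus type.

Holley's criterion shows that $\psi+\xi^2\phi$ dominates $\psi^+$. Indeed, compare the two derivatives $\partial_v\mathcal H$.

- Where $\phi=0$, they are equal.
- In the intermediate region, the shift adds $\xi^2\Delta\phi$. By (2.3), it also subtracts at least $\kappa\xi^2\phi$.
- Where $\phi=1$, we have $\Delta\phi\le0$ and $V'(a-\xi^2)-V'(a)\le-1/2$. All other differences are $O(\theta)$.

Thus we can couple the fields so that $\psi\ge\psi^+$ on $\Omega^+$. Symmetrically, $\psi\le\psi^-$ on $\Omega^-$, where $-\psi^-$ is of plus type and has boundary value $M$.

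A *contour* of $\psi^+$ is a component of $\{i:P_i\text{ is unclean}\}$, where points within $100\ell$ are joined. Its *hull* is its $50\ell$-neighborhood with the holes filled in. A contour is *external* if its hull is maximal. The complement of the external hulls is connected, so $P_i$ is plus-clean for every $i$ outside them.

Each hole has connected boundary, so its collar has a single sign. A hole with a minus collar does not meet the support of the weights, because that support is unbounded and connected by steps of at most $2\ell$. Flipping the field in such a hole is therefore a symmetry.

Lemma 2.2, with $g\equiv M$, now shows that prescribed external contours of total size $n$ occur with probability at most
$$e^{-cnM^2\xi}.\tag{7.1}$$
Sites frozen at $M$ do not affect the proof of that lemma.

### 7.2. Proof of Proposition 4.2(a)

We use cluster swapping [Sh] and the absolute-value FKG property [LO]. Let $\psi=s+t$ and $\psi'=s-t$ be independent samples. Given $s$, the field $t$ is a ferromagnet with even site potentials. Open each edge $uv$ independently with probability $(1-e^{-4t_ut_v})_+$.

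Flipping the sign of $t$ on any cluster preserves the law. Let $F$ depend on the field in a set $S$, and let $F'$ be a sum of single-site functions on a set $S'$. Flipping the clusters that meet $S'$ gives
$$\operatorname{Cov}(F,F')=\tfrac12\mathbb E\big[(F(\psi)-F(\psi'))(F'(\psi)-F'(\psi'));\ S\leftrightarrow S'\big].\tag{7.2}$$
By Lemma 2.1, the fourth moment of $D_Q$ is at most $\xi^C$. So it suffices to show that a cube is connected to distance $d\ell$ with probability at most $e^{-cAd}$.

**Crossing one box.** Let $Z$ be the set of sites $v\in\Omega^\sigma$ with $\sigma s_v<0.9M$, for either sign $\sigma$. Call $P_i$ *massive* if $|Z\cap P_i|\le400\delta_2\xi^3$. This holds whenever $i$ is outside all hulls of the four comparison fields of $\psi$ and $\psi'$. If $\delta_2$ is small, a massive box $P$ satisfies
$$3\kappa\sup_v\sum_{w\in Z\cap P}G(v,w)e^{c|v-w|/\xi}\le C\delta_2^{2/3}\le\tfrac12.\tag{7.3}$$

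Give $t$ boundary values in $[0,\xi^2]$ on $\partial P$, and let $g(v)=\mathbb Et_v\ge0$. Integration by parts, (2.3) and the first Griffiths inequality give
$$(-\Delta+\kappa)g\le3\kappa1_Zg.$$
By (7.3) and the maximum principle, $g(v)\le C\xi^2e^{-c\operatorname{dist}(v,\partial P)/\xi}$. Moreover, $g(v)=\mathbb E[|t_v|;v\leftrightarrow\partial P]$.

With these boundary values, the joint law of $|t|$ and the edges is positively associated. Indeed, the density of $|t|$ is log-supermodular by the second Griffiths inequality. Given $|t|$, the edges follow a random-cluster measure that increases with $|t|$.

Boundary values of mixed signs amount to conditioning this law on a decreasing event. So the bound on $\mathbb E[|t_v|;v\leftrightarrow\partial P]$ holds for them too.

Call $P_i$ *crossed* if it is massive, $|t|\le\xi^2$ on it and on its boundary, and a site within $\ell$ of $i$ is connected to $\partial P_i$. The first edge $vw$ of such a connection is open with probability at most $4\xi^2|t_w|$. Hence $P_i$ is crossed with probability at most $\xi^Ce^{-cA}\le e^{-cA/2}$, conditionally on $s$ and on everything outside $P_i$.

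**Long connections.** Follow an open path of diameter $d\ell$ on the grid $\ell\mathbb Z^3$. Each grid site it visits is in a hull, or has a crossed box, or has a box on which or on whose boundary $\max|t|>\xi^2$. At each step, record the external contour or the box, and skip to the last visit to that hull or site.

This produces a chain of distinct objects of total size $n\ge cd$, and there are at most $C^n$ such chains. The objects fall into six classes: four kinds of contours and two kinds of boxes. One class has total size at least $n/6$. By (7.1), the crossing bound, or Lemma 2.1, the chain has probability at most $e^{-cAn}$. For boxes, we apply these bounds to a separated subfamily. Summing over $n$ proves (a). ∎

The same estimates show that, for every $f\ge0$ and every site $u$,
$$\sum_vf_v\,\mathbb E[t_ut_v]\le C\|Gf\|_\infty+\xi^{-20}\|f\|_1.\tag{7.4}$$
Indeed, $g(u)=\sum_vf_v\mathbb E[t_ut_v\mid s]$ satisfies $(-\Delta+\kappa)g\le f+3\kappa1_Zg$. Consider the box $P_i$ with $i$ nearest to $u$. If it is massive, then by (7.3) the source contributes at most $2\|Gf\|_\infty$, and the boundary values are damped by $e^{-cA}$. By (7.1), it fails to be massive with probability at most $e^{-cM^2\xi}$.

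### 7.3. Proof of Proposition 4.2(b)

Let $\tilde U_v(a)=V(a)+\omega_v\log\cosh\theta a-\kappa a^2/2$ and $\alpha=G\partial b_Q$. The derivative of the Hamiltonian in the direction $\alpha$ is
$$\nabla_\alpha\mathcal H=\langle\partial b_Q,\psi\rangle+\sum_v\alpha_v\tilde U_v'(\psi_v)+\text{const}.$$
Let $S$ be the symmetric difference of $Q$ and $Q+e$, which consists of two faces. Then $D_Q=F-\nabla_\alpha\mathcal H+\text{const}$, where
$$F=\sum_{v\in S}\pm\log\cosh\theta\psi_v+\sum_v\alpha_v\tilde U_v'(\psi_v).$$
Define $\alpha'$ and $F'$ from $Q'$ in the same way. Integration by parts gives
$$\operatorname{Cov}(D_Q,D_{Q'})=\operatorname{Cov}(F,F')-\mathbb E\nabla_\alpha F'-\mathbb E\nabla_{\alpha'}F+\sum_v\alpha_v\alpha_v'\,\mathbb E\tilde U_v''+\langle\partial b_Q,G\partial b_{Q'}\rangle.$$
The last term is at most $A^4M^2/\xi+\xi^{-1/3}$, since the pair is tame.

Tameness also gives $|\alpha|\le AM/\xi$, and $|Gb|\le CAM$ within $2\ell$ of $Q$ and $Q'$. By Lemma 2.1, $|\psi|\le CAM$ within $\ell$ of the two cubes, except with probability $\xi^{-100}$. Farther from $Q$, we have $|\alpha|\le C\xi e^{-c\operatorname{dist}(\cdot,Q)/\xi}$.

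So, up to an error $\xi^{-1}$, we may assume that the term of $F$ at $v$ has Lipschitz constant
$$f_v=A^CM\big(\xi^{-2}1_S(v)+\xi^{-3}1\{\operatorname{dist}(v,Q)\le\ell\}\big).$$
This function satisfies $\|f\|_1\le A^CM$ and $\|Gf\|_\infty\le A^CM/\xi$. The same holds for the function $f'$ associated with $F'$.

The second and third terms are then at most $(AM/\xi)\cdot A^CM$. The fourth is at most $C\ell^3(AM/\xi)^2A^2\kappa$. For the first, apply (7.2) site by site, and use $\mathbb E[|t_ut_v|;u\leftrightarrow v]=\mathbb E[t_ut_v]$ together with (7.4):
$$|\operatorname{Cov}(F,F')|\le2\sum_{u,v}f_uf_v'\,\mathbb E[t_ut_v]+\xi^{-1}\le A^CM^2/\xi.$$
Each of the first four terms is thus at most $A^CM^2/\xi$, which proves (b). ∎
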